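# The logarithmic Kodaira dimension of an affine surface is a smooth invariant of its Stein domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two smooth complex affine surfaces whose Stein domains are diffeomorphic as oriented manifolds have the same logarithmic Kodaira dimension. This is a logarithmic analogue of Van de Ven's conjecture. For surfaces of logarithmic general type, the diffeomorphism is isotopic to one that extends to minimal completions, and all logarithmic plurigenera agree.

## Vocabulary

– A *configuration* is a connected finite union $D$ of closed surfaces, possibly non-orientable, immersed in an oriented 4-manifold with only transverse double points. Its regular neighbourhood $\mathcal T(D)$ is a plumbing in the sense of [Ne], and we set $M(D)=\partial\mathcal T(D)$.

– A component $C$ of $D$ has an Euler characteristic $\chi(C)$, that of the abstract surface. Its *weight* $w(C)$ is its normal Euler number. Its *valence* $v(C)$ is the number of double points on it, self-crossings being counted twice. A sphere of valence $\le2$ is *linear*, and every other component is a *node*.

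– A *chain* is a possibly empty string of linear components joining two nodes, which may coincide. A *twig* is a non-empty string of linear components going from a node to a free end. A *fork* is a sphere of valence 3 adjacent to two spheres of valence 1 and weight $-2$.

– An *exceptional class* on a smooth projective surface $Z$ is the pull-back of a $(-1)$-curve under a birational morphism from $Z$ to a smooth surface.

## 1. Introduction

Let $X$ be a smooth connected complex affine surface. Its intersection with a large ball of the ambient affine space is a compact oriented smooth 4-manifold with boundary, well defined up to diffeomorphism. We call it the *core* of $X$ and denote it by $X_0$. It is the manifold underlying the Stein, or Liouville, domain of $X$. Write $X=Z\setminus D$, with $Z$ smooth projective and $D$ a normal crossing divisor. The *logarithmic plurigenera* are $\overline P_m(X)=h^0(Z,m(K_Z+D))$, and their order of growth is the *logarithmic Kodaira dimension* $\overline\kappa(X)\in\{-\infty,0,1,2\}$.

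Van de Ven conjectured that the Kodaira dimension of a projective surface is a smooth invariant. The proof was completed by Friedman–Qin [FQ] and by Pidstrigach, and the plurigenera are smooth invariants too [FM, Br]. For open surfaces the corresponding statement is false. Serre's non-affine $\mathbb A^1$-bundle over an elliptic curve has $\overline\kappa=-\infty$, while $(\mathbb C^*)^2$ has $\overline\kappa=0$, and in both cases the exterior of the divisor at infinity is $T^2\times D^2$. It is also false for affine varieties of higher dimension: the square of Ramanujam's surface has $\overline\kappa=4$, and its core is a ball.

As far as we know, the case of affine surfaces has remained open. The closest result is due to McLean [Mc], who asked to what extent $\overline\kappa$ is a *symplectic* invariant and proved that it is one for acyclic surfaces. The related works [LZ, LN] study symplectic pairs in which the divisor is part of the data. Our main result is the following.

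**Theorem A.** *Let $X$ and $X'$ be smooth affine surfaces. If there is an orientation-preserving diffeomorphism $X_0\to X'_0$, then $\overline\kappa(X)=\overline\kappa(X')$.*

In particular, $\overline\kappa$ is an invariant of the Liouville deformation class of every smooth affine surface.

The core does not determine the completion or the plurigenera. For instance, let $E$ be an elliptic curve. The surfaces $\mathbb C^*\times(\mathbb P^1\setminus\{0,1,\infty\})$ and $\mathbb C^*\times(E\setminus\{0\})$ have the same core, the product of a circle with a handlebody of genus two. The first is rational with $\overline P_1=2$, and the second is irrational with $\overline P_1=1$. This cannot happen in general type.

**Theorem B.** *If moreover $\overline\kappa(X)=2$, the diffeomorphism is isotopic to one that extends to a diffeomorphism of pairs $(Z,D)\to(Z',D')$ between minimal completions, and $\overline P_m(X)=\overline P_m(X')$ for all $m\geq1$.*

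We do not prove Theorem A for an arbitrary diffeomorphism or symplectomorphism between the open manifolds, which identifies the cores only up to an $h$-cobordism of their boundaries. For such maps, and even for homeomorphisms, we obtain the following.

**Theorem C.** *Suppose there is an orientation-preserving homeomorphism $X\to X'$. If $X$ contains no curve isomorphic to $\mathbb A^1$, then $\overline\kappa(X)\le\overline\kappa(X')$. If $X$ is acyclic, then $\overline\kappa(X)=\overline\kappa(X')$.*

Our starting point is the method of Marín and Mattei [MM]. They reduce a conjugacy between germs of plane curves to dimension three, make it compatible with the Jaco–Shalen–Johannson (JSJ) decomposition, and extend it across the exceptional divisor. Related statements are due to Popescu-Pampu [PP] for singularity links and appear in [AEMS, AO] for certain star-shaped plumbings. We apply the method to the divisor at infinity. That divisor is indefinite, and the example above shows that the extension need not exist. The obstruction comes from fibres of $\mathbb C^*$-fibrations contained in $D$, and we remove them by surgery. We then conclude by a combinatorial argument if surgery was needed, and by Seiberg–Witten theory if it was not.

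The paper is organized as follows.

– Section 2 collects what we need about completions, Zariski decompositions and $\mathbb C^*$-fibrations.

– Section 3 studies the 3-manifold at infinity, proves the extension result, and constructs closed models to which it applies.

– Section 4 proves Theorems A and C.

– Section 5 proves Theorem B.

## 2. Completions of affine surfaces

### 2.1. Cores and equivalences

A *completion* $(Z,D)$ of $X$ has $Z$ smooth projective and $D=\sum D_i$ a reduced normal crossing divisor, whose components may have self-crossings. We write $K=K_Z$. The completion is *minimal* if no linear component of $D$ is a $(-1)$-curve. Every curve of $Z$ meets $D$, and $D$ is connected and supports an ample divisor $A=\sum a_iD_i$ with all $a_i>0$ [Go]. The core $X_0$ is the exterior of $\mathcal T(D)$, and we write $M=M(D)$. Objects attached to $X'$ carry a prime.

An *equivalence* between $X$ and $X'$ is a homotopy equivalence of pairs $(X_0,\partial X_0)\to(X_0',\partial X_0')$ of degree $+1$. An orientation-preserving homeomorphism $X\to X'$ yields one: restrict it to a large core and retract along the collar at infinity of $X'$.

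**Lemma 2.1.** *The vanishing of $\overline P_1(X)$ is invariant under equivalences.*

*Proof.* Let $g$ be the sum of the geometric genera of the $D_i$, let $b$ be the first Betti number of the dual graph, and let $c$ be the dimension of the space of relations between the classes $[D_i]$. Let $p_g$ and $q$ be the geometric genus and irregularity of $Z$.

Since $D$ is connected and supports an ample divisor, the images of its components generate the Albanese variety of $Z$. Thus $q\le g$, and $H^1(\mathcal O_Z)\to H^1(\mathcal O_D)$ is injective. The residue sequence gives
$$\overline P_1(X)=p_g+(g-q)+b.$$
By the Hodge index theorem, the span of the $[D_i]$ is non-degenerate with one positive direction. Hence
$$b^+(X_0)=2p_g,\qquad b_1(X_0)=2q+c,\qquad b_1(M)=2g+b+c.$$
So $\overline P_1(X)=0$ exactly when $b^+(X_0)=0$ and $b_1(M)=b_1(X_0)$. ∎

### 2.2. Zariski decomposition

By theorems of Kawamata and Fujita [Ka, Fu2], $\overline\kappa(X)\ge0$ if and only if $K+D$ is pseudo-effective. In that case let $K+D=P+N$ be the Zariski decomposition. Then $P$ is semiample, and $\overline\kappa(X)$ is $0$, $1$ or $2$ according as $P\equiv0$, or $P\not\equiv0$ and $P^2=0$, or $P^2>0$.

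For any negative definite collection of curves there is a nef class $G$ with $G^2>0$ orthogonal to all of them. It is obtained by adding to $A$ a suitable effective combination of these curves.

**Lemma 2.2.** *Suppose that $K+D\equiv Q+R$, where $Q$ and $R$ are $\mathbb Q$-divisors, $R$ is effective, $Q^2\ge0$ and $Q\cdot A\ge0$. Then $\overline\kappa(X)\ge0$ and $P^2\ge P\cdot Q$. Moreover $\overline\kappa(X)\ge1$ if $Q\cdot A>0$, and $\overline\kappa(X)=2$ if $Q^2>0$.*

*Proof.* The class $Q$ lies in the closure of the positive cone. It is therefore pseudo-effective, and it is big if $Q^2>0$. Also $P^2=P\cdot(K+D)\ge P\cdot Q$. If $P\equiv0$, take $G$ as above, orthogonal to $N$. Then $0=G\cdot(K+D)\ge G\cdot Q$, so $Q\equiv0$ by the Hodge index theorem. ∎

**Lemma 2.3.** *The negative part $N$ is a non-negative combination of components of $D$ and of exceptional classes.*

*Proof.* We prove this with $D$ replaced by any effective $\mathbb Q$-divisor $B$ such that $K+B$ is pseudo-effective, by induction on the Picard number. Subtracting $\min(B,N)$ from both $B$ and $N$, we may assume that they have no common component.

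If $N\ne0$, some component $E$ of $N$ satisfies $(K+B)\cdot E=N\cdot E<0$. Then $E$ is a $(-1)$-curve and $\mu=B\cdot E<1$. Let $\sigma:Z\to Z_1$ contract it, and put $B_1=\sigma_*B$. We have $K+B=\sigma^*(K_{Z_1}+B_1)+(1-\mu)E$, so the negative parts satisfy $N=\sigma^*N_1+(1-\mu)E$. The induction hypothesis applied to $N_1$ concludes the proof. ∎

### 2.3. Fibres of $\mathbb C^*$-fibrations

Suppose that $Z$ has a $\mathbb P^1$-fibration whose fibre $F$ satisfies $F\cdot D=2$, and let $D_h$ be the horizontal part of $D$. A fibre is *full* if it is contained in $D$. A vertical $(-1)$-curve $E$ is *removable* in either of the following cases:

- $E\not\subset D$ and $E\cdot D=1$;
- $E$ is a linear component of $D$ and $E\cdot D_h\le1$.

Curves of the first kind are the half-point attachments of [Fu1]. The next lemma is a variant of the description of fibres given there.

**Lemma 2.4.** *A singular fibre without removable curves is of one of the following types.*

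*(i) It is a string $T^++E+T^-$, where $E$ is its only $(-1)$-curve and its only component outside $D$. The strings $T^\pm$ are non-empty, and $D_h$ meets each end of the fibre once.*

*(ii) It is full, it is a string with weights $(-2,-1,-2)$, and $D_h$ meets the middle curve once.*

*Proof.* Recall that a $(-1)$-curve of multiplicity $\mu$ in a fibre has at most two neighbours in it, whose multiplicities add up to $\mu$. If $\mu=1$, the fibre contains another $(-1)$-curve. This implies:

$(*)$ *If the string joining two components of multiplicity one, possibly equal, contains all the $(-1)$-curves of a fibre, then it is the whole fibre.*

Indeed, a $(-1)$-curve of the string then has all its neighbours in the string. Contract it and argue by induction.

Let $S$ be the smallest string containing the components that meet $D_h$. We claim that every $(-1)$-curve $E$ of the fibre outside $S$ is removable. This is clear if $E\subset D$. Otherwise, consider the components that $E$ separates from $S$. They are not in $D$, because $D$ is connected. They would thus be complete curves in $X$, so there are none, and $E\cdot D=1$. Hence all the $(-1)$-curves of our fibre lie in $S$.

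Suppose that $D_h$ meets only components of multiplicity one. By $(*)$ the fibre is $S$, and $D_h$ meets each end once. A $(-1)$-curve $E$ of $S$ is not removable, so $E\not\subset D$ and $E$ meets $D$ on both sides. Since $D$ is connected, all the other components are in $D$. Thus $E$ is the only $(-1)$-curve, and so it is not an end. This is type (i).

Otherwise $S$ is a single curve $C$ of multiplicity two, and it is the only $(-1)$-curve. It lies in $D$, for otherwise the rest of the fibre would be disjoint from $D$. As it is not removable, it has two neighbours in the fibre, both in $D$ and of multiplicity one. Contracting $C$ and applying $(*)$ gives type (ii). ∎

## 3. Topology at infinity

### 3.1. Seifert blocks

Let $D$ be a configuration that has a node and whose twigs have all weights $\le-2$. Each chain gives a thickened torus in $M(D)$. The complement of these thickened tori consists of one Seifert block $M_C$ for each node $C$. Each twig attached to $C$ gives a solid torus in $M_C$ around a singular fibre, whose order $d\ge2$ is the determinant of the twig. The base orbifold $O_C$ satisfies
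$$\chi(O_C)=\chi(C)-v(C)+\sum 1/d. \tag{1}$$
If $M_C$ has boundary, then $\chi(O_C)\le\chi(C)-(v(C)+1)/2$. If in addition $\chi(C)<v(C)$, which is automatic for orientable $C$, it follows that $\chi(O_C)\le0$, with equality only for a fork.

We shall use elementary transformations on a linear $0$-curve of a completion, which blow up one of its points and contract its strict transform. If the curve has two distinct neighbours, they transfer weight from one to the other. If it has valence one, they change the weight of its neighbour at will. A linear component of positive weight becomes a $0$-curve after blow-ups. Therefore, if a string contains a weight $\ge0$, we can produce a $0$-curve at either prescribed end of that string.

In particular, suppose that the boundary of a minimal completion is itself a string, or has a twig containing a weight $\ge0$. A boundary which is a string contains a weight $\geq0$, since it is not negative definite. So in both cases:

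$(\dagger)$ *$X$ has a completion whose boundary contains a $0$-curve $F$ of valence one.*

Then $F$ is nef and $(K+D)\cdot F=-1$, so $\overline\kappa(X)=-\infty$. If $(\dagger)$ fails, a minimal boundary is either a cycle of linear components, or has a node and twigs with all weights $\le-2$.

**Proposition 3.1.** *If $\overline\kappa(X)\ge0$, then $M$ is aspherical. If in addition $\pi_1(M)$ is virtually solvable, then $\overline\kappa(X)=0$ and some finite étale cover of $X$ has $\overline P_1>0$.*

*Proof.* Take a minimal completion. Let $B$ be the *bark* of its twigs, that is, the $\mathbb Q$-divisor supported on them such that $K+D-B$ is orthogonal to their components. Its coefficient on the component adjacent to the node is $1/d$. Thus $(K+D-B)\cdot C$ equals $0$ if $C$ is linear, and $-\chi(O_C)$ if $C$ is a node.

Let $R$ be an effective $\mathbb Q$-divisor with $R\sim_{\mathbb Q}K+D$. Since the twigs are negative definite, $R\ge B$. Hence
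$$0\le (R-B)\cdot A=-\sum_{C\text{ node}}a_C\,\chi(O_C). \tag{2}$$

If $D$ is a cycle, $M$ is a torus bundle. If $M$ is a single closed block, (2) gives $\chi(O_C)\le0$. Otherwise $M$ is a union of aspherical blocks along incompressible tori. In all cases $M$ is aspherical.

If $\pi_1(M)$ is virtually solvable, no $O_C$ is hyperbolic. Then (2) forces $R=B$ for every choice of $R$. So $\overline\kappa(X)=0$, and a non-zero section of $m(K+D)$ vanishes nowhere on $X$. Its $m$-th root is a logarithmic 2-form on a finite étale cover of $X$. ∎

We call $M$ *large* if it is aspherical and $\pi_1(M)$ is not virtually solvable.

### 3.2. Reduced configurations and extension to dimension four

**Definition 3.2.** A configuration $D$ is *reduced* if $M(D)$ is large and:

- (R1) every linear component has weight $\le-2$;
- (R2) every node $C$ satisfies $\chi(C)<v(C)$;
- (R3) no fork of weight $-1$ is adjacent to a node.

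The next proposition adapts the construction of [MM, §4]. It makes no definiteness assumption.

**Proposition 3.3.** *Let $D$ and $D'$ be reduced. Every homotopy equivalence $g:M(D)\to M(D')$ of degree $+1$ is homotopic to the restriction of an orientation-preserving diffeomorphism $(\mathcal T(D),D)\to(\mathcal T(D'),D')$. If $g$ is a diffeomorphism, it is isotopic to such a restriction.*

*Proof. Step 1: the JSJ decomposition.* Consider a chain or twig $\gamma$ with weights $-b_1,\dots,-b_l$, where $b_i\ge2$. In the homology of a torus of the corresponding part of $M(D)$, let $u_0$ be the meridian of the initial node, and $u_1,\dots,u_l$ the meridians of the components. Let $u_{l+1}$ be the meridian of the final node or, for a twig, the class that bounds in the solid torus. With coherent orientations,
$$u_{i-1}+u_{i+1}=b_iu_i,\qquad \det(u_i,u_{i+1})=1,\qquad\det(u_0,u_{l+1})>0. \tag{3}$$
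In particular, the fibres of the two blocks at the ends of a chain have different slopes.

By §3.1 and largeness, every block has a hyperbolic base, except the blocks of forks. A block with hyperbolic base has a unique Seifert fibration up to isotopy. The block of a fork of weight $w$ is the twisted interval bundle over the Klein bottle. It has exactly one other fibration, over the Möbius band, whose fibre is the primitive boundary class that is torsion in the homology of the block. The plumbing relations show that this class is $u'=u_1+(w+1)u_0$.

Write $u_i=x_iu_0+y_iu'$, so that $x_0=1$ and $x_1=-w-1$. By (3), the sequence $x_i$ is non-decreasing if $w\le-2$ and strictly decreasing if $w\ge-1$. Thus $u_{l+1}=\pm u'$ only if $w=-1$ and $l=0$, which (R3) excludes. Two forks cannot be joined by a chain, because $\pi_1(M(D))$ would then be virtually solvable.

So no choice of fibrations matches across a chain, and our blocks are the JSJ pieces; see [AFW, §§1.5–1.6].

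*Step 2: a fibre-preserving representative.* By [Wa, Sc1], $g$ is homotopic to a diffeomorphism. We now use the uniqueness up to isotopy of the JSJ tori and of the Seifert fibrations; for closed non-Haken blocks see [Sc2, BO]. The two fibrations of the block of a fork have different bases and cannot be exchanged. After an isotopy, $g$ therefore maps blocks to blocks and preserves their fibrations. We may also assume that it maps the thickened or solid torus of each $\gamma$ onto that of a chain or twig $\gamma'$.

Then $g_*u_0=\pm u_0'$ and $g_*u_{l+1}=\pm u'_{l'+1}$. The two signs agree, by (3) and the preservation of orientation. The $u_i$ are the lattice points on the bounded edges of the convex hull of the non-zero lattice points in the cone spanned by $u_0$ and $u_{l+1}$. It follows that $l=l'$, and that $g_*u_i=\pm u_i'$ with one sign for all $i$.

*Step 3: extension.* The manifold $\mathcal T(D)$ is the union of disc bundles over the nodes with discs removed, and of one piece $U_\gamma$ for each $\gamma$. The piece $U_\gamma$ carries a $T^2$-action and is determined equivariantly by the sequence $(u_i)$. So there is a diffeomorphism $G_\gamma:U_\gamma\to U_{\gamma'}$ that preserves the configurations and is equivariant for the isomorphism of tori given by $g_*$.

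The group $\mathrm{Diff}(S^1)$ retracts onto $O(2)$. After a fibre-preserving isotopy, we may therefore assume that $g$ is linear on the circle bundles over the punctured nodes and agrees with the $G_\gamma$ near their boundary tori. It then extends linearly to the disc bundles.

On a solid torus, $g$ is isotopic to $G_\gamma$ relative to the boundary. On a thickened torus $T^2\times[0,1]$, the map $G_\gamma^{-1}g$ is isotopic relative to the boundary to a twist $(x,t)\mapsto(\lambda(t)x,t)$, where $\lambda$ is a loop in $T^2$. This twist extends to $U_\gamma$ as $p\mapsto\lambda(\tau(p))\cdot p$, where $\tau:U_\gamma\to[0,1]$ is a smooth invariant extension of $t$, equal to $0$ and $1$ on the two faces shared with the disc bundles. These extensions preserve the configurations and fit together. ∎

### 3.3. Surgery on full fibres

In the setting of §2.3, suppose that there is a full fibre, and that every full fibre is smooth or of type (ii). We perform in dimension four the absorption moves of [Ne].

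First contract each full fibre of type (ii) to a smooth fibre. Every full fibre now has a neighbourhood $\mathbb P^1\times\{|t|\le1\}$ in which $D_h$ is $\{z=0,\infty\}$ or $\{z^2=t\}$. Over each point of the circle $|t|=1$, it consists of two antipodal points. Replace this neighbourhood by $B^3\times S^1$, and join each antipodal pair by a diameter. This adds to $D_h$ an annulus in the first case and a Möbius band in the second.

We obtain a closed oriented manifold $Z^\flat$ with a configuration $D^\flat$ whose exterior is still $X_0$. The configuration consists of one component $H$ coming from $D_h$, and of the vertical components of $D$ outside the full fibres. If $D_h$ is irreducible, $H$ is non-orientable. If $D_h=H_1+H_2$, then $H$ is oriented as $H_1-H_2$, and $w(H)=w(H_1)+w(H_2)$. Each surgery lowers the Euler characteristic and the valence by the same amount, so
$$\chi(H)-v(H)=\sum_{C\subset D_h}\bigl(\chi(C)-v(C)\bigr). \tag{4}$$

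The same surgeries turn a minimal ruled model of $Z$ into $\partial(\Sigma\times B^3)$, where $\Sigma$ is the base with discs removed. Thus $Z^\flat$ is a connected sum of copies of $S^1\times S^3$ and $\overline{\mathbb{CP}}{}^2$. The group $H_2(Z^\flat;\mathbb Z)$ has an orthogonal basis of classes of square $-1$, unique up to order and signs. It is given by the exceptional classes of any contraction of the remaining singular fibres to smooth ones.

**Proposition 3.4.** *If $M$ is large, $X$ has a completion of one of the following kinds:*

*(a) it is minimal and $D$ is reduced;*

*(b) it has a fibration as above, and $D^\flat$ is reduced.*

We call $(Z,D)$ an *algebraic model* of $X$ in case (a), and $(Z^\flat,D^\flat)$ a *fibred model* in case (b).

*Proof.* Suppose first that $(\dagger)$ holds. Then $F$ is a fibre of a $\mathbb P^1$-fibration, and its neighbour $S$ is a section. The vertical $(-1)$-curves of $D$ are linear, and we contract them until none is left. Each connected component $\Gamma_j$ of $D-S-F$ is then a $0$-curve or a negative definite tree without $(-1)$-curves. By the splitting rule of [Ne, §2],
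$$M\cong\ \#_{2g(S)}(S^1\times S^2)\ \#\ M(\Gamma_1)\ \#\cdots\#\ M(\Gamma_k).$$
No summand is simply connected [Mu]. Since $M$ is aspherical, $g(S)=0$, $k=1$, and $\Gamma_1$ is negative definite.

Make $S^2=0$ by elementary transformations on $F$. Now $S$ is the only full fibre of a new fibration, with $S\cdot D=2$. Its horizontal components are $F$ and one component of $\Gamma_1$. So $D^\flat$ has the same weighted graph as $\Gamma_1$, and is reduced.

Suppose now that $(\dagger)$ fails, and take a minimal completion. By largeness $D$ has a node and satisfies (R2), and its twigs have all weights $\le-2$. If $D$ is not reduced, there are two possibilities.

- If (R1) fails, a chain contains a weight $\ge0$. We produce in this chain a $0$-curve $F$ adjacent to a node.
- Otherwise (R3) fails at a fork $C$ with end components $T_1,T_2$. We put $F=T_1+2C+T_2$.

In both cases $F$ is a full fibre with $F\cdot D=2$. One component of $D_h$ is a node, and the other, if any, is a node or has valence two. Contract vertical linear $(-1)$-curves of $D$ until none is left. They lie in chains, so the remaining valences do not change. By Lemma 2.4, the full fibres are now smooth or of type (ii). Formula (4) gives $\chi(H)<v(H)$. Hence $H$ is a node, and $D^\flat$ satisfies (R1) and (R2).

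Suppose that a fork $C$ of $D^\flat$ violates (R3). Its end components $T_1,T_2$ are vertical. If $C$ were vertical, $T_1+2C+T_2$ would be a full fibre, and all these have been removed. So $C=H$, and all the components are orientable. With suitable orientations, the class $T_1+2C+T_2$ has square zero and non-zero intersection with the adjacent node. This is impossible in the negative definite manifold $Z^\flat$. ∎

## 4. Proof of the main theorem

In §§4.1 and 4.2 we assume only that $X$ and $X'$ are equivalent.

### 4.1. Reduction to dimension three

The manifolds $M$ and $M'$ are homotopy equivalent. If they are not aspherical, Proposition 3.1 gives $\overline\kappa(X)=\overline\kappa(X')=-\infty$.

Suppose that their fundamental group is virtually solvable. Then both dimensions are $-\infty$ or $0$. If $\overline\kappa(X)=0$, a finite étale cover of $X$ has $\overline P_1>0$. The corresponding cover of $X'$ is an equivalent affine surface, so it has $\overline P_1>0$ by Lemma 2.1. Since $\overline\kappa$ is invariant under finite étale covers, $\overline\kappa(X')=0$. By symmetry, the two dimensions agree.

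There remains the case where $M$ is large. Choose models by Proposition 3.4. By Proposition 3.3, after a homotopy the equivalence extends to a homotopy equivalence $\Phi$ of degree $+1$ between the closed models. It restricts to a diffeomorphism between neighbourhoods of the configurations, taking one configuration to the other. If the equivalence is a diffeomorphism, the homotopy can be taken to be an isotopy, and $\Phi$ is a diffeomorphism.

An algebraic model has $b^+\ge1$ and a fibred model has $b^+=0$. So the two models are of the same kind.

### 4.2. Fibred models

The two fibrations need not correspond under $\Phi$, which may even send $H$ to a vertical component. We compare them through a combinatorial object that does not refer to the fibration.

A *diagram* consists of a connected plumbing graph without loops, a finite set $\mathcal E$, and an incidence relation between vertices and elements of $\mathcal E$, such that:

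- (D1) a sphere $C$ is incident to exactly $-w(C)$ elements;
- (D2) the number of elements incident to two distinct vertices has the same parity as the number of edges joining them.

An element is *private* if it is incident to exactly one vertex. We define two moves.

- (α) Delete a private element, and add 1 to the weight of its vertex.
- (β) Take a sphere of weight $-1$ which has valence one, or has valence two and distinct neighbours. Blow it down and delete its unique incident element.

In move (β), (D2) shows that the deleted element is incident exactly to the sphere and to its neighbours. Both moves therefore preserve (D1) and (D2).

**Lemma 4.1.** *All maximal sequences of moves starting from a given diagram end in isomorphic diagrams.*

*Proof.* Every move shrinks $\mathcal E$. By induction on its size, it is enough to show that two distinct moves either commute or have isomorphic results.

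Moves that delete different elements commute. This is immediate unless both are of type (β). In that case (D2) shows that the two spheres are not adjacent, so neither move affects the other.

Two distinct moves that delete the same element are both of type (β), because the element deleted in (β) is not private. By (D2), the two spheres are adjacent, and any third vertex is adjacent to both or to neither. Exchanging the two spheres is then an automorphism of the diagram. Edge signs cause no difficulty, since only their product around the possible triangle matters. ∎

Blow up the self-crossings of $D^\flat$, which are the singular points of $D_h$, and do the same for $X'$. Define a diagram $\mathcal G$ from the graph of the new $D^\flat$, taking for $\mathcal E$ the orthogonal basis of $H_2(Z^\flat;\mathbb Z)$. Declare $e$ incident to $C$ when their intersection number is odd.

The intersection number of $e$ with a vertical component is $0$ or $\pm1$, and with a section it is $0$ or $1$. This gives (D1). Property (D2) holds because $\mathcal E$ is an orthonormal basis modulo 2.

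The map $\Phi$ preserves the plumbing graph, the basis up to signs, and the intersection numbers modulo 2. The effect of blowing up a self-crossing is determined by these data. Hence $\mathcal G\cong\mathcal G'$.

Now contract removable curves until none is left. We get a pair $(Z_1,D_1)$ whose horizontal boundary $D_h$ is still smooth. Contracting a removable component of $D$ does not change the open surface, and acts on the diagram by (β). Contracting a removable curve $E\not\subset D$ acts by (α). It replaces the open surface by the affine complement of $E$, and it preserves $\overline\kappa$, since $K+D$ is the pull-back of its image.

During this process we perform no new surgery, even if new full fibres appear. Let $\mathcal G_1$ be the resulting diagram. The boundary of its plumbing is $M(D_1)$.

**Lemma 4.2.** *The diagram $\mathcal G_1$ has no private element.*

*Proof.* We use Lemma 2.4. Contract a fibre of type (i) step by step to a smooth fibre. Consider the string formed by its components and the two branches of $D_h$. Each resulting exceptional class has intersection $\pm1$ with exactly three members of this string, and $0$ with the others. At most one of the three is a branch of $D_h$, and at most one is $E$. So the class is incident to at least two vertices. For a fibre of type (ii), the two exceptional classes are incident to four and three vertices. ∎

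Move (β) creates no private element and does not change the boundary of the plumbing. So a maximal sequence of moves starting from $\mathcal G_1$ ends in a diagram with boundary $M(D_1)$. The same holds for $X'$, and Lemma 4.1 gives
$$M(D_1)\cong M(D_1').$$
The equality $\overline\kappa(X)=\overline\kappa(X')$ now follows from the next lemma, a form of Kawamata's canonical bundle formula.

**Lemma 4.3.** *We have $\overline\kappa(X)=-\infty$ if $M(D_1)$ is not aspherical, $\overline\kappa(X)=1$ if it is large, and $\overline\kappa(X)=0$ otherwise.*

*Proof.* Suppose that $D_1$ contains $r$ smooth fibres and $s$ fibres of type (ii). Surgery on all of them leaves one component, with the strings $T^\pm$ attached to it. So $M(D_1)$ is Seifert fibred over an orbifold $O$ with
$$\chi(O)=\chi(D_h)-2r-s-\sum(1-1/d),$$
where $d$ runs over the determinants of the strings $T^\pm$.

Let $B$ be the bark of these strings and of the $(-2)$-curves in the fibres of type (ii). It is effective, with negative definite support. The class $K_{Z_1}+D_1-B$ is orthogonal to $F$ and to all but one component of each singular fibre. It is therefore orthogonal to all vertical curves, and numerically equal to $\delta F$ for some $\delta\in\mathbb Q$. Intersecting with $D_h$ gives $2\delta=-\chi(O)$.

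If $\delta\ge0$, then $\delta F+B$ is the Zariski decomposition. So $\overline\kappa=1$ for $\delta>0$, and $\overline\kappa=0$ for $\delta=0$. If $\delta<0$, a nef class of positive square orthogonal to $B$ is negative on $K_{Z_1}+D_1$, so $\overline\kappa=-\infty$. Finally, a closed Seifert manifold is aspherical exactly when $\chi(O)\le0$, and large exactly when $\chi(O)<0$. ∎

### 4.3. Algebraic models

Here $\Phi$ maps $(Z,D)$ to $(Z',D')$. Since $D$ is connected and all its crossings are positive, $\Phi$ either preserves or reverses the orientations of all the components. Replacing $X'$ by its complex conjugate changes neither its orientation nor its plurigenera. So we may assume that $\Phi$ preserves them.

Identify the rational cohomology of $Z$ and $Z'$ through $\Phi$, so that $[D_i]=[D_i']$. Adjunction gives
$$K\cdot D_i=K'\cdot D_i\quad\text{for all } i. \tag{5}$$
The class $A$ is ample on $Z'$ too, by Nakai's criterion, since every curve of $Z'$ meets $D'$.

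We use the following results of Seiberg–Witten theory [Wi, Ta, FM, OT]. Let $\mathcal B(Z)$ be the set of Chern classes of the spin$^c$ structures with non-zero invariant. If $b^+=1$, the invariant is taken in the Taubes chamber determined by the component of $\{x^2>0\}$ that contains the ample classes. Then:

- $\mathcal B(Z)$ is invariant under orientation-preserving diffeomorphisms, provided they preserve that component when $b^+=1$;
- $-K\in\mathcal B(Z)$;
- every element of $\mathcal B(Z)$ has the form $2L-K$, with $L$ an effective divisor, possibly zero.

**Lemma 4.4.** *If $\Phi$ is a diffeomorphism, then $K=K'$, and every exceptional class of either surface is the class of an effective divisor on the other.*

*Proof.* As $A$ is ample on both surfaces, $\mathcal B(Z)=\mathcal B(Z')$. So $-K'=2L-K$ with $L$ effective on $Z$. By (5), $L\cdot A=0$, hence $L=0$.

An exceptional class $e$ of $Z'$ generates the homology of a smooth connected summand $\overline{\mathbb{CP}}{}^2$. Complex conjugation on this summand gives a diffeomorphism inducing the reflection $x\mapsto x+2(x\cdot e)e$, which preserves the components of $\{x^2>0\}$. Applying it to $-K$, we get $2e-K\in\mathcal B(Z)$. So $e$ is effective on $Z$. The other direction is symmetric. ∎

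**End of the proof of Theorem A.** Suppose that $\overline\kappa(X')\ge0$. By Lemmas 2.3 and 4.4, we have $K+D=P'+N'$ in cohomology, and $N'$ is the class of an effective $\mathbb Q$-divisor on $Z$. Thus $P'$ is a $\mathbb Q$-divisor class on $Z$. It satisfies $P'^2\ge0$ and $P'\cdot A\ge0$, and $P'\cdot A>0$ unless $P'\equiv0$. Lemma 2.2 with $Q=P'$ gives
$$\overline\kappa(X)\ge\overline\kappa(X'),\qquad P^2\ge P\cdot P'. \tag{6}$$
The first inequality is trivial when $\overline\kappa(X')=-\infty$. Exchanging $X$ and $X'$ concludes the proof. ∎

### 4.4. Proof of Theorem C

For the first assertion, §§4.1 and 4.2 allow us to assume that the models are algebraic. We may also assume that $\overline\kappa(X)\ge0$. By Fujita's lemma [Fu1, (6.20)], if such an affine surface contains no curve isomorphic to $\mathbb A^1$, then $N$ is supported on $D$.

Regard $N$ as a divisor supported on $D'$, and put $Q=K'+D'-N$. We have $K'^2=K^2$, since this number is determined by the Euler characteristic and the signature. Together with (5), this gives $Q^2=P^2$ and $Q\cdot A=P\cdot A$. Lemma 2.2, applied on $Z'$, gives $\overline\kappa(X')\ge\overline\kappa(X)$.

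Now let $X$, and hence $X'$, be acyclic. An acyclic surface with $\overline\kappa=2$ contains no affine line [MT], so this value is preserved. An acyclic surface with $\overline\kappa\le0$ is isomorphic to $\mathbb C^2$ [Fu1]. In that case neither $M$ nor $M'$ is aspherical, and both dimensions are $-\infty$. The only remaining value is $1$. ∎

## 5. Plurigenera of surfaces of general type

Suppose that $\overline\kappa(X)=2$. The semiample class $P$ defines a birational morphism $\pi:Z\to Y$ onto a normal surface, contracting exactly the curves orthogonal to $P$. Let $V$ be the group of divisors supported on these curves.

**Proposition 5.1.** *The group $V$ is generated by components of $D$ and exceptional classes, all orthogonal to $P$. For $m\ge2$,*
$$\overline P_m(X)=\max_{v\in V}\ \chi\bigl(Z,\mathcal O_Z(m(K+D)+v)\bigr).$$

*Proof.* Put $\Delta=\pi_*D$. The pair $(Y,\Delta)$ is log canonical, $K_Y+\Delta$ is ample, and its pull-back is $P$. We have $\Delta\ne0$, because $P\cdot A>0$. Every contracted curve meets the connected divisor $D$, so its image lies on $\Delta$. The numerical pull-back of $\Delta$ thus has a positive coefficient on every exceptional curve. It follows that $Y$ is log terminal, that is, it has quotient singularities.

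Let $\rho:\widetilde Y\to Y$ be the minimal resolution. The image of $D-N$ in $\widetilde Y$ is $\rho^*(K_Y+\Delta)-K_{\widetilde Y}\ge\rho^*\Delta$. So every exceptional curve of $\rho$ is the image of a component of $D$. These components and the exceptional classes of $Z\to\widetilde Y$ generate $V$.

Let $\mathcal F=\mathcal O_Y(m(K_Y+\Delta))$, so that $\overline P_m(X)=h^0(\mathcal F)$. For small $\varepsilon>0$, the pair $(Y,(1-\varepsilon)\Delta)$ is Kawamata log terminal and $(m-1)(K_Y+\Delta)+\varepsilon\Delta$ is ample. Kawamata–Viehweg vanishing gives $h^0(\mathcal F)=\chi(\mathcal F)$.

For $\mathcal L=\mathcal O_Z(m(K+D)+v)$, the sheaf $\pi_*\mathcal L$ has finite colength in $\mathcal F$. Hence
$$\chi(\mathcal L)=\chi(\pi_*\mathcal L)-h^0(R^1\pi_*\mathcal L)\le\chi(\mathcal F).$$
Since the singularities are rational, $\pi^*\mathcal F/\text{torsion}$ is invertible, with direct image $\mathcal F$ and no higher direct image [Es]. It has the form above for some $v\in V$, and it gives equality. ∎

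**Proof of Theorem B.** A fibred model has $(K+D)\cdot F=0$, which is impossible when $K+D$ is big. So the models are algebraic, and §4.1 provides the required diffeomorphism $\Phi$ of minimal completions. The formula in the proof of Lemma 2.1 gives $\overline P_1(X)=\overline P_1(X')$.

By (6) and its symmetric form, $P\cdot P'$ is at most $P^2$ and at most $P'^2$. The Hodge index theorem gives $P\cdot P'\ge\sqrt{P^2P'^2}$. So all three numbers are equal, and $P=P'$.

By Lemma 4.4, each of the generators of $V$ in Proposition 5.1 is the class of an effective divisor on $Z'$. This divisor is orthogonal to the nef class $P'$, so it belongs to $V'$. By symmetry, $V$ and $V'$ define the same cohomology classes. Finally $K=K'$, and $\chi(\mathcal O_Z)=\chi(\mathcal O_{Z'})$ since this number is an oriented topological invariant. Riemann–Roch and Proposition 5.1 give $\overline P_m(X)=\overline P_m(X')$ for all $m\ge2$. ∎
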